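\documentclass[oneside]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{assumption*}{Assumption}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\D{\mathrm{d}}
\newcommand\ve{\varepsilon}
\newcommand\cJ{\mathcal{J}}
\newcommand\cH{\mathcal{H}}
\newcommand\1{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Couplings and comparison for degenerate Isaacs equations]{Couplings of jumps and the sharp regularity threshold for comparison in degenerate Isaacs equations with smooth L\'evy kernels}
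\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the comparison principle for degenerate integro-differential Bellman--Isaacs equations of any order $\sigma\in[1,2)$ whose state-dependent L\'evy densities are smooth in the jump variable and of class $C^s$ in the state variable for some $s>\sigma$. No ellipticity, symmetry, convexity, coercivity or L\'evy--It\^o structure is assumed. In dimension $d\ge2$ the threshold is sharp: comparison can fail for every $s\in(1,\sigma)$. In particular, comparison holds for every bounded family of L\'evy-type operators in the H\"ormander class $S^\sigma_{1,0}$ with $\sigma<2$. The proof couples the L\'evy measures at two nearby states one dyadic scale at a time, by thinning or by a displacement followed by thinning, and pays for the unmatched jumps with a small convex change of unknown.
\end{abstract}

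\maketitle

\section{Introduction}

Control problems and zero-sum games for Markov processes with jumps lead to Bellman--Isaacs equations
\begin{equation}\label{eq:isaacs}
F(x,u)\coloneqq\sup_{\alpha\in\mathcal A}\inf_{\beta\in\mathcal B}
\big\{c^{\alpha\beta}(x)u(x)-L^{\alpha\beta}u(x)-\ell^{\alpha\beta}(x)\big\}=0,
\qquad x\in\Omega\subset\R^d,
\end{equation}
where each $L^{\alpha\beta}$ is an operator of L\'evy type. If the processes may degenerate, the value function need not be smooth, and it is identified through the comparison principle for viscosity solutions. For diffusions this principle is due to Ishii~\cite{Ishii}. It requires no ellipticity, only Lipschitz square roots of the diffusion matrices, and these exist whenever the matrices have bounded second derivatives~\cite{PS}. For jumps of infinite variation with a state-dependent L\'evy measure, no counterpart of this statement has been available. The question is raised by Guillen, Mou and \'Swi\k{e}ch~\cite[Sec.~1]{GMS}, and Ciomaga, L\^e, Ley and Topp~\cite[Sec.~1]{CLLT} count it among the most important open questions in the field.

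The aim of this paper is to answer the question for L\'evy densities that are smooth in the jump variable, and to find how much regularity in the state variable is then needed. Our tools come from the work of Gonz\'alez C\'azares, Kramer-Bang and Mijatovi\'c~\cite{GKM} on small-time limit theorems. They couple two jump measures either by thinning a common Poisson measure, so that as many jumps as possible coincide, or by keeping the jumps in one-to-one correspondence and changing their sizes. We use both operations in the doubling of variables, choosing between them at each scale of jumps.

We show that the critical smoothness in the state variable equals the order of the operators. Above it, comparison holds for semicontinuous sub- and supersolutions on any open set, for kernels that may be skewed and may vanish, and in the presence of drift and degenerate diffusion. Below it, comparison can fail even for H\"older continuous functions and symmetric kernels.

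\subsection{Summary of our results}

Write the density of the small jumps of $L^{\alpha\beta}$ as $k^{\alpha\beta}(x,z)|z|^{-d-\sigma}$, where $\sigma\in[1,2)$ and $k^{\alpha\beta}\ge0$. Suppose that $|\partial_z^mk^{\alpha\beta}|\le\Lambda|z|^{-|m|}$ for sufficiently many derivatives. Table~\ref{tab:results} summarises our results.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}\hline
Regularity in $x$ & Comparison principle for~\eqref{eq:isaacs} & Reference\\ \hline
$C^s$ with $s>\sigma$ & holds for every $d\ge1$ & Theorem~\ref{thm:main}(a)\\ \hline
$C^s$ with $1<s<\sigma$ & can fail for every $d\ge2$ & Theorem~\ref{thm:main}(b)\\ \hline
symbols bounded in $S^\sigma_{1,0}$ & holds for every $d\ge1$ & Corollary~\ref{cor:symbols}\\ \hline
\end{tabular}
\medskip
\caption{The main results, for every order $\sigma\in[1,2)$.}\label{tab:results}
\end{table}

\subsection{A heuristic account of the couplings}

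To compare a subsolution $u$ with a supersolution $v$, one maximises $u(x)-v(y)-|x-y|^2/\ve$. At the maximum, put $h=|x-y|$ and $p=2(x-y)/\ve$. It is known that $h^2/\ve\to0$ as $\ve\to0$, but $p$ may be unbounded. Under the thinning coupling, the jumps shared by $x$ and $y$ cost nothing. The others have relative intensity $h$ and cost $|z|^2/\ve$ each. Their total is of order $|p|$, which is too large.

We first replace $u$ by a slightly convex function of $u$, and $v$ by a slightly concave function of $v$. This changes the equation very little, and it produces a favourable term proportional to the squared increments of $u$ and $v$. The term is used in two ways. For jumps much smaller than $h$, the increments are comparable to at least $|p\cdot z|$, so the gain is quadratic in $p$ and beats the linear cost. For larger jumps, it bounds the cost of unmatched jumps by a squared Hellinger distance.

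One term remains when the kernels are skewed. The compensators of the jumps of size $r$ differ by about $hr^{1-\sigma}$, and this difference is multiplied by $p$. We cancel it exactly by displacing the jumps of $x$ in the direction of $x-y$ before thinning. Smoothness in $z$ ensures that the jumps of each scale fill a ball. This gives the quadratic gain in every direction and leaves room for the displacement.

\subsection{Comparison with the literature}

Comparison is classical for finite L\'evy measures~\cite{AT} and for jumps of finite variation~\cite{Sayah,Soner}. For higher orders it is known for operators in L\'evy--It\^o form, whose L\'evy measures are images of a fixed measure under maps that are Lipschitz in $x$~\cite{BI,JK}. Couplings of L\'evy measures entered the subject in~\cite{GMS}, where comparison is proved under a Lipschitz condition in a transport metric. The abstract theory in~\cite{DFKN} likewise assumes a coupling that controls the growth of the squared distance. The transport condition fails for some $C^\infty$ kernels, see Example~\ref{ex:gaps}. The other results for general L\'evy measures known to us rely on a separate source of regularity: a priori smoothness of a solution or ellipticity~\cite{GMS,MS}, or a coercive superlinear gradient term~\cite{CLLT}. These papers allow rough dependence on $z$, which we do not. None of them covers the degenerate equation~\eqref{eq:isaacs} of order $\sigma>1$ with general smooth kernels.

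Several ingredients of the proof have a history. Thinning and displacement are taken from~\cite{GKM}, whose last section observes that one may thin first and transport the remaining jumps. We apply the two in the opposite order. Keeping the common mass of two L\'evy measures also appears in~\cite{CLLT}, and the overlap of a L\'evy measure with its translate underlies the refined basic coupling~\cite{LW}. Convex changes of unknown are standard for equations with quadratic growth in the gradient~\cite{BM}. Their role here resembles that of coupling by change of measure~\cite{ATW}, and the resulting mixture of transport and Hellinger costs is in the spirit of~\cite{LMS}. The counterexample follows the pattern of Girsanov's degenerate diffusion~\cite{Girsanov}. Our main contribution is the estimate in Theorem~\ref{thm:cost}.

\subsection{Organisation of the article}

Section~\ref{sec:main} contains the assumptions and the main results. Section~\ref{sec:couplings} bounds the cost of two couplings of arbitrary finite jump measures. Section~\ref{sec:upper} sums these bounds over all scales for smooth kernels. The counterexample is constructed in Section~\ref{sec:lower}, and the main results are proved in Section~\ref{sec:proofs}. Section~\ref{sec:conclusion} records what is left open. Appendix~\ref{app} proves a version of the Jensen--Ishii lemma.

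\section{Assumptions and main results}\label{sec:main}

Let $\Omega\subset\R^d$ be open, possibly equal to $\R^d$, let $\mathcal A$ and $\mathcal B$ be nonempty sets, and fix $\sigma\in[1,2)$. Dropping the superscript $\alpha\beta$, the operators in~\eqref{eq:isaacs} are
\begin{equation}\label{eq:L}
\begin{split}
L\phi(x)={}&\tr\big(\Sigma(x)\Sigma(x)^\top D^2\phi(x)\big)+b(x)\cdot D\phi(x)
+\int_{\R^d}\big(\phi(x+z)-\phi(x)\big)\rho_x(\D z)\\
&+\int_{|z|<1}\big(\phi(x+z)-\phi(x)-D\phi(x)\cdot z\big)\frac{k(x,z)}{|z|^{d+\sigma}}\,\D z .
\end{split}
\end{equation}
Here $\Sigma$ is matrix-valued, $k\ge0$, and $\rho_x$ is a finite measure that contains the large jumps. In the following assumptions, the constants $\Lambda,c_0>0$ and the modulus $\omega$ (continuous, non-decreasing, $\omega(0)=0$) do not depend on $(\alpha,\beta)$.

\begin{assumption*}[A]
The functions $\Sigma,b,c,\ell$ are bounded by $\Lambda$, and $c\ge c_0$. The functions $\Sigma,b$ are $\Lambda$-Lipschitz, and $c,\ell$ have modulus of continuity $\omega$. Moreover, $\rho_x(\R^d)\le\Lambda$, $|\rho_x-\rho_y|(\R^d)\le\omega(|x-y|)$ and $\rho_x(\{|z|>T\})\le\omega(1/T)$ for all $x,y\in\R^d$ and $T>0$.
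\end{assumption*}

\begin{assumption*}[X$_s$]
For all $x,y\in\R^d$ and $0<|z|<1$, we have
$|k(x,z)^{1/s}-k(y,z)^{1/s}|\le\Lambda|x-y|$.
\end{assumption*}

\begin{assumption*}[Z$_N$]
For every $x\in\R^d$, the function $k(x,\cdot)$ is $C^N$ on $\{0<|z|<1\}$ and
$|\partial_z^mk(x,z)|\le\Lambda|z|^{-|m|}$ for all multi-indices $m$ with $0\le|m|\le N$.
\end{assumption*}

\begin{remark}\label{rem:Cs}
For $s\in(1,2]$, we say that $k$ is of class $C^s$ in $x$ if $D_xk(\cdot,z)$ is $(s-1)$-H\"older on $\R^d$, uniformly in $(z,\alpha,\beta)$. By Lemma~\ref{lem:root} below, this implies Assumption~(X$_s$). In particular, bounded second derivatives in $x$ give~(X$_2$). No lower bound on $k$ is imposed, so $\sigma$ is only an upper bound on the order of the jump part.
\end{remark}

We use the standard notion of solution, see~\cite{BI,CS}. Given a bounded Borel function $u$, a function $\phi\in C^2(\R^d)$ and an open ball $B_\delta(x)$, let $\phi_\delta$ equal $\phi$ on $B_\delta(x)$ and $u$ elsewhere.

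\begin{defin}
A bounded upper semicontinuous $u:\R^d\to\R$ is a \emph{subsolution} of~\eqref{eq:isaacs} if $F(x,\phi_\delta)\le0$ whenever $x\in\Omega$, $\phi(x)=u(x)$ and $\phi\ge u$ on $B_\delta(x)$. A bounded lower semicontinuous function is a \emph{supersolution} if the same holds with both inequalities reversed. The \emph{comparison principle} holds if every subsolution $u$ and supersolution $v$ with $u\le v$ on $\R^d\setminus\Omega$ satisfy $u\le v$ on $\R^d$.
\end{defin}

\subsection{The comparison principle and its threshold}

\begin{theorem}\label{thm:main}
Let $\sigma\in[1,2)$.\\
{\normalfont(a)} Let $s\in(\sigma,2]$ and let $N\ge16(d+1)/(s-\sigma)$ be an integer. Under Assumptions~{\normalfont(A)}, {\normalfont(X$_s$)} and~{\normalfont(Z$_N$)}, the comparison principle holds for~\eqref{eq:isaacs} on every open set $\Omega$. In particular, there is at most one bounded continuous solution with given values outside $\Omega$.\\
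{\normalfont(b)} Let $d\ge2$ and $s\in(1,\sigma)$. There is an equation~\eqref{eq:isaacs} on the unit ball for which the comparison principle fails, although it satisfies~{\normalfont(A)}, {\normalfont(X$_s$)} and, for every $N$, {\normalfont(Z$_N$)}. Its kernels are even in $z$ and of class $C^s$ in $x$, and $\Sigma,b,\rho$ vanish.
\end{theorem}

Part~(a) takes a simple form in terms of symbols. The symbol of a pure-jump operator of L\'evy type, with drift $b$ and L\'evy measures $\nu_x$, is
\[
q(x,\zeta)=-ib(x)\cdot\zeta+\int\big(1-e^{iz\cdot\zeta}+iz\cdot\zeta\,\1_{\{|z|<1\}}\big)\nu_x(\D z).
\]

\begin{corollary}\label{cor:symbols}
Let $L^{\alpha\beta}$ be pure-jump operators of L\'evy type whose symbols are bounded in $S^\sigma_{1,0}$ for some $\sigma\in[1,2)$, that is,
$|\partial_x^m\partial_\zeta^nq^{\alpha\beta}(x,\zeta)|\le C_{m,n}(1+|\zeta|)^{\sigma-|n|}$
for all multi-indices $m,n$. Let $c^{\alpha\beta}$ and $\ell^{\alpha\beta}$ be as in Assumption~{\normalfont(A)}. Then the comparison principle holds for~\eqref{eq:isaacs} on every open set.
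\end{corollary}

\subsection{Transport bounds alone do not suffice}

\begin{example}\label{ex:gaps}
Let $\theta\ge0$ be smooth, nonzero and supported in $\{1<|w|<3/2\}$. Let $a\ge0$ be smooth, bounded and non-constant, with bounded derivatives. The kernel $k(x,z)=a(x)\sum_{j\ge1}\theta(2^jz)$ satisfies~(X$_2$) and every~(Z$_N$). Its L\'evy measure $\nu_x$ vanishes on the shells $\{\frac342^{-j}\le|z|\le2^{-j}\}$, and $\nu_x(\{|z|>2^{-j}\})=m_ja(x)$ with $m_j>0$.

Consider any transport plan from $\nu_x$ to $\nu_y$, with the origin acting as a reservoir of mass. It must carry mass at least $m_j|a(x)-a(y)|$ across the $j$-th shell. Its cost for $|z-z'|^q$ is therefore at least $2^{-(j+2)q}m_j|a(x)-a(y)|$, which is not $O(|x-y|^q)$ for any $q>1$. The exponent $q=1$ is unavailable, because the jumps have infinite variation where $a>0$. Thus Assumption~A of~\cite{GMS} fails, and there is no L\'evy--It\^o representation with a jump map that is Lipschitz in $L^2$. Discarding the jumps above a fixed size does not help, since the shells accumulate at the origin. Theorem~\ref{thm:main}(a) applies to any uniformly bounded family of such kernels.
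\end{example}

\section{Two couplings of jump measures}\label{sec:couplings}

Throughout this section and the next, fix $\ve>0$, $\eta\in(0,1]$ and $\xi\in\R^d$, and set
\[
h\coloneqq|\xi|,\qquad p\coloneqq2\xi/\ve,\qquad A\coloneqq h^2/\ve .
\]
We call a pair of bounded Borel functions $f,g:\R^d\to\R$ \emph{admissible} if, for all $z,z'\in\R^d$,
\begin{equation}\label{eq:adm}
f(z)-g(z')\le p\cdot(z-z')+\frac{|z-z'|^2}{\ve},\qquad
f(z)\le p\cdot z+\frac{|z|^2}{\ve},\qquad
g(z)\ge p\cdot z-\frac{|z|^2}{\ve}.
\end{equation}
These are the inequalities satisfied by the increments of two functions at a maximum point of the doubling of variables. Fix an admissible pair. For finite measures $\mu,\nu$ with bounded support, define the \emph{cost}
\[
\cJ(\mu,\nu)\coloneqq\int\big(f(z)-\eta f(z)^2-p\cdot z\big)\mu(\D z)-\int\big(g(z)+\eta g(z)^2-p\cdot z\big)\nu(\D z).
\]
If $\mu,\nu$ have densities $m,n$ with respect to a measure $\pi$, write $\mu\wedge\nu\coloneqq\min\{m,n\}\pi$ and let $\cH(\mu,\nu)\coloneqq\|\sqrt m-\sqrt n\|_{L^2(\pi)}$ be the Hellinger distance.

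\subsection{Thinning}

Under the thinning coupling of~\cite{GKM}, common jumps have intensity $\mu\wedge\nu$ and unmatched jumps have intensities $(\mu-\nu)^+$ and $(\nu-\mu)^+$. Splitting the cost accordingly gives the following bound.

\begin{proposition}\label{prop:thin}
We have
\[
\cJ(\mu,\nu)\le\frac1\ve\int|z|^2\,|\mu-\nu|(\D z)-\frac\eta4\int_{\{|\xi\cdot z|\ge|z|^2\}}(p\cdot z)^2\,(\mu\wedge\nu)(\D z).
\]
\end{proposition}

\begin{proof}
By~\eqref{eq:adm}, the integrand against $(\mu-\nu)^+$ is at most $f(z)-p\cdot z\le|z|^2/\ve$, and the integrand against $(\nu-\mu)^+$ is at most $p\cdot z-g(z)\le|z|^2/\ve$. Since $f\le g$, the integrand against $\mu\wedge\nu$ is at most $-\eta(f^2+g^2)$. Suppose that $|\xi\cdot z|\ge|z|^2$, which means $|z|^2/\ve\le|p\cdot z|/2$. If $p\cdot z\le0$, then $f(z)\le p\cdot z/2\le0$. Otherwise $g(z)\ge p\cdot z/2>0$. In both cases $f(z)^2+g(z)^2\ge(p\cdot z)^2/4$.
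\end{proof}

\subsection{Displacement followed by thinning}

For $t\in\R^d$, let $\mu^t$ be the image of $\mu$ under $z\mapsto z+t$. We now thin $\mu^t$ against $\nu$, so that a matched pair of jumps has the form $(z-t,z)$. Matched pairs have total intensity $M(t)\coloneqq(\mu^t\wedge\nu)(\R^d)$.

\begin{proposition}\label{prop:shift}
For every $t\in\R^d$,
\begin{equation}\label{eq:shift}
\cJ(\mu,\nu)\le\frac{\cH(\mu^t,\nu)^2}{\eta}+\frac{M(t)|t|^2}{\ve}-p\cdot\Big(M(t)\,t+\int z\,(\mu-\nu)(\D z)\Big).
\end{equation}
\end{proposition}

\begin{proof}
Put $f_t(z)\coloneqq f(z-t)$. Then $\int(f-\eta f^2)\D\mu=\int(f_t-\eta f_t^2)\D\mu^t$, and $f_t-g\le|t|^2/\ve-p\cdot t$ by~\eqref{eq:adm}. Let $m,n$ be the densities of $\mu^t,\nu$ with respect to $\mu^t+\nu$. Where $m\ge n$ and $m>0$,
\[
(f_t-\eta f_t^2)m-(g+\eta g^2)n\le(f_t-g)n+f_t(m-n)-\eta f_t^2m\le(f_t-g)n+\frac{(m-n)^2}{4\eta m}.
\]
Where $n>m$, the left-hand side is likewise at most
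\[
(f_t-g)m-g(n-m)-\eta g^2n\le(f_t-g)m+\frac{(m-n)^2}{4\eta n}.
\]
Since $(m-n)^2\le4\max\{m,n\}(\sqrt m-\sqrt n)^2$, integrating and adding the compensators gives~\eqref{eq:shift}.
\end{proof}

\section{Upper bounds on the cost for smooth kernels}\label{sec:upper}

Let $\sigma,s,N$ be as in Theorem~\ref{thm:main}(a), let $k$ satisfy~(X$_s$) and~(Z$_N$), and let $x,y\in\R^d$ satisfy $x-y=\xi$. Set
\[
\kappa\coloneqq(s-\sigma)/4,\qquad\text{so that}\qquad(2d+2)s/N\le\kappa\le1/4 .
\]
Fix a smooth $\chi\ge0$ with compact support in $\{1/2<|w|<2\}$ and $\sum_{j\in\mathbb Z}\chi(2^jz)=1$ for $z\ne0$. The L\'evy measure of the small jumps at $x$ is the sum over $j\ge0$ of
\[
\nu_{x,j}(\D z)\coloneqq\1_{\{|z|<1\}}\chi(2^jz)k(x,z)|z|^{-d-\sigma}\D z .
\]
In this section, $C,c_1,c_2,\dots$ and $h_0\le1$ denote positive constants depending only on $d,\sigma,s,N,\Lambda$.

\begin{theorem}\label{thm:cost}
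There are $C$ and $h_0$ such that, if $h\le h_0$, then for every admissible pair and every $n\ge0$,
\[
\sum_{j=0}^n\cJ(\nu_{x,j},\nu_{y,j})\le C\big(A+h^\kappa/\eta\big).
\]
\end{theorem}

If $h=0$, each term is non-positive by Proposition~\ref{prop:thin}. We assume $0<h\le h_0$ from now on and decrease $h_0$ when needed.

\subsection{The shape of the kernel on one scale}

The following lemma is well known. For $s=2$ it is Glaeser's inequality~\cite{Glaeser}.

\begin{lemma}\label{lem:root}
Let $s\in(1,2]$ and $H>0$. If $\theta:\R^d\to[0,\infty)$ is $C^1$ with $|D\theta(w)-D\theta(w')|\le H|w-w'|^{s-1}$ for all $w,w'$, then $\theta^{1/s}$ is Lipschitz with constant $2H^{1/s}$.
\end{lemma}

\begin{proof}
By adding a constant that then tends to zero, we may assume $\theta>0$. A step of length $t$ against the gradient gives $0\le\theta(w)-t|D\theta(w)|+Ht^s$. Taking $t=(\theta(w)/H)^{1/s}$ yields $|D\theta|\le2H^{1/s}\theta^{1-1/s}$, which implies the claim.
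\end{proof}

Fix $j\ge0$, write $r\coloneqq2^{-j}$ and $\cJ_j\coloneqq\cJ(\nu_{x,j},\nu_{y,j})$, and define
\[
\theta_x(w)\coloneqq\1_{\{r|w|<1\}}\chi(w)k(x,rw)|w|^{-d-\sigma},\qquad
\lambda\coloneqq\max\{\|\theta_x\|_\infty,\|\theta_y\|_\infty\}^{1/s}\le C .
\]
Then $\int\varphi\,\D\nu_{x,j}=r^{-\sigma}\int\varphi(rw)\theta_x(w)\D w$ for bounded Borel $\varphi$, and similarly at $y$. Assumption~(X$_s$) gives $|\theta_x^{1/s}-\theta_y^{1/s}|\le Ch$. Since $1<s\le2$, it follows that
\begin{equation}\label{eq:diff}
\|\theta_x-\theta_y\|_\infty\le Ch\lambda^{s-1},\qquad
\cH(\nu_{x,j},\nu_{y,j})^2\le Cr^{-\sigma}h^s .
\end{equation}
With $e\coloneqq\xi/h$, we also have
\begin{equation}\label{eq:Delta}
e\cdot\int z\,(\nu_{x,j}-\nu_{y,j})(\D z)=r^{1-\sigma}\Delta,\qquad
\Delta\coloneqq\int(e\cdot w)(\theta_x-\theta_y)(w)\D w,\qquad|\Delta|\le Ch\lambda^{s-1}.
\end{equation}

We call the scale $j$ \emph{strong} if $j\ge1$ and $\lambda>\max\{r,h\}^{1-\kappa}$, and \emph{weak} otherwise. On a strong scale,
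\begin{equation}\label{eq:strong}
\lambda\ge\max\{r,h\}\qquad\text{and}\qquad h/\lambda\le h^\kappa .
\end{equation}

\begin{lemma}\label{lem:ball}
On a strong scale there are $w_0\in\R^d$ and $\varrho\in(0,1]$ such that
\[
\min\{\theta_x,\theta_y\}\ge\lambda^s/2\ \text{ on }B_{2\varrho}(w_0),\qquad
\|D^2\theta_x\|_\infty\le C\lambda^s\varrho^{-2},\qquad
\varrho^{-2d-2}\le C\lambda^{-\kappa}.
\]
\end{lemma}

\begin{proof}
Since $j\ge1$, the indicator in the definition of $\theta_x$ equals one on the support of $\chi$. By~(Z$_N$), the functions $\theta_x,\theta_y$ are therefore bounded by $C$ in $C^N(\R^d)$. The Landau--Kolmogorov inequality~\cite{Kolmogorov} states that $\|\varphi^{(m)}\|_\infty\le C_N\|\varphi\|_\infty^{1-m/N}\|\varphi^{(N)}\|_\infty^{m/N}$ for $0<m<N$ and $\varphi\in C^N(\R)$ with $\varphi,\varphi^{(N)}$ bounded. Applied along lines, it bounds the derivatives of order $m\in\{1,2\}$ of $\theta_x$ and $\theta_y$ by $C\lambda^{s-ms/N}$.

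Let $w_0$ be a point where one of the two functions equals $\lambda^s$, and set $\varrho\coloneqq c_1\lambda^{s/N}$. If $c_1$ is small, then $\varrho\le1$ and this function is at least $3\lambda^s/4$ on $B_{2\varrho}(w_0)$. By~\eqref{eq:diff} and~\eqref{eq:strong}, $\|\theta_x-\theta_y\|_\infty\le Ch^\kappa\lambda^s\le\lambda^s/4$ if $h_0$ is small. This proves the first claim. The second is the case $m=2$ above. The third holds because $(2d+2)s/N\le\kappa$ and $\lambda\le C$.
\end{proof}

\subsection{Selecting the coupling on each scale}

Weak scales carry so little mass that no displacement is needed.

\begin{lemma}\label{lem:weak}
On a weak scale,
\[
\cJ_j\le\begin{cases}
CA\,h^{s-2-\kappa}r^{2-\sigma},& r\le h,\\
C\eta^{-1}h^sr^{-\sigma}+CA\,r^{3\kappa},& r>h.
\end{cases}
\]
\end{lemma}

\begin{proof}
We have $\lambda\le C\max\{r,h\}^{1-\kappa}$, also when $j=0$. As $0<s-1\le1$, this gives $\lambda^{s-1}\le C\max\{r,h\}^{s-1-\kappa}$. If $r\le h$, Proposition~\ref{prop:thin} and~\eqref{eq:diff} yield $\cJ_j\le C\ve^{-1}r^{2-\sigma}h\lambda^{s-1}$, and $h/\ve=A/h$. If $r>h$, Proposition~\ref{prop:shift} with $t=0$, together with~\eqref{eq:diff} and~\eqref{eq:Delta}, yields
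\[
\cJ_j\le C\eta^{-1}h^sr^{-\sigma}+|p|r^{1-\sigma}|\Delta|\le C\eta^{-1}h^sr^{-\sigma}+CA\,r^{s-\sigma-\kappa}.
\]
It remains to note that $s-\sigma-\kappa=3\kappa$.
\end{proof}

On strong scales well below $h$, the negative term in Proposition~\ref{prop:thin} removes all dependence on $\ve$.

\begin{lemma}\label{lem:small}
On a strong scale with $r\le h^{1+\kappa}$, we have $\cJ_j\le C\eta^{-1}h^{s-2-\kappa}r^{2-\sigma}$.
\end{lemma}

\begin{proof}
Let $B$ be the ball of radius $\varrho/2$ centred at $w_0\pm\frac32\varrho e$, with the sign chosen so that $\pm e\cdot w_0\ge0$. Then $B\subset B_{2\varrho}(w_0)\subset\{|w|<2\}$ and $|e\cdot w|\ge\varrho$ on $B$. Lemma~\ref{lem:ball} and~\eqref{eq:strong} give $\varrho\ge c_2h^{\kappa/4}$, so $h\varrho\ge4r$ if $h_0$ is small. Hence, for $z=rw$ with $w\in B$,
\[
|\xi\cdot z|\ge hr\varrho\ge4r^2\ge|z|^2\qquad\text{and}\qquad|p\cdot z|\ge|p|r\varrho .
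\]
Proposition~\ref{prop:thin}, \eqref{eq:diff} and Lemma~\ref{lem:ball} now give
\[
\cJ_j\le r^{2-\sigma}\big(C|p|\lambda^{s-1}-c_3\eta|p|^2\lambda^s\varrho^{d+2}\big)\le C\eta^{-1}r^{2-\sigma}\lambda^{s-2}\varrho^{-d-2},
\]
where we maximised over $|p|$. Finally, $\lambda^{s-2}\varrho^{-d-2}\le C\lambda^{s-2-\kappa}\le Ch^{s-2-\kappa}$.
\end{proof}

On the remaining scales we choose the displacement so that the last term of~\eqref{eq:shift} vanishes.

\begin{lemma}\label{lem:large}
On every strong scale, we have $\cJ_j\le C\eta^{-1}h^{s-\kappa}r^{-\sigma}+CA\,r^{3\kappa}$.
\end{lemma}

\begin{proof}
Take $t=r\tau e$ with $\tau\in[-\varrho,\varrho]$. Then $M(t)=r^{-\sigma}m(\tau)$, where
\[
m(\tau)\coloneqq\int\min\{\theta_x(w-\tau e),\theta_y(w)\}\D w\ge c_4\lambda^s\varrho^d,
\]
since the integrand is at least $\lambda^s/2$ on $B_\varrho(w_0)$. The function $m$ is continuous. By~\eqref{eq:Delta}, \eqref{eq:strong} and Lemma~\ref{lem:ball},
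\[
\frac{|\Delta|}{\varrho\,m(\pm\varrho)}\le C\,\frac h\lambda\,\varrho^{-d-1}\le Ch^{\kappa/2}<1
\]
if $h_0$ is small. The intermediate value theorem provides $\tau\in[-\varrho,\varrho]$ with $\tau m(\tau)+\Delta=0$, and then $|\tau|\le Ch\lambda^{-1}\varrho^{-d}$. As $p$ is parallel to $e$, the last term of~\eqref{eq:shift} is zero for this $\tau$.

The second term of~\eqref{eq:shift} satisfies
\[
\frac{M(t)|t|^2}{\ve}=\frac{r^{2-\sigma}|\Delta||\tau|}{\ve}\le CA\,r^{2-\sigma}\lambda^{s-2}\varrho^{-d}\le CA\,r^{2-\sigma}\lambda^{s-2-\kappa}\le CA\,r^{3\kappa},
\]
because $\lambda\ge r$. For the first term, Lemmas~\ref{lem:root} and~\ref{lem:ball} show that $\sqrt{\theta_x}$ is Lipschitz with constant $C\lambda^{s/2}\varrho^{-1}$. Both $\theta_x$ and its translate vanish outside $B_3(0)$. Using $\lambda\ge h$, we obtain
\[
\cH(\nu_{x,j}^t,\nu_{x,j})^2\le Cr^{-\sigma}\tau^2\lambda^s\varrho^{-2}\le Cr^{-\sigma}h^2\lambda^{s-2}\varrho^{-2d-2}\le Cr^{-\sigma}h^{s-\kappa}.
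\]
The triangle inequality for $\cH$ and~\eqref{eq:diff} give the same bound for $\cH(\nu_{x,j}^t,\nu_{y,j})^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cost}]
Use Lemma~\ref{lem:weak} on weak scales, Lemma~\ref{lem:small} on strong scales with $r\le h^{1+\kappa}$, and Lemma~\ref{lem:large} on the others. Summing over $r\in\{1,1/2,1/4,\dots\}$,
\begin{align*}
\sum_{j=0}^n\cJ_j
&\le C(A+\eta^{-1})h^{s-2-\kappa}\sum_{r\le h}r^{2-\sigma}
+C\eta^{-1}h^{s-\kappa}\sum_{r>h^{1+\kappa}}r^{-\sigma}+CA\sum_{r}r^{3\kappa}\\
&\le C(A+\eta^{-1})h^{3\kappa}+C\eta^{-1}h^{(3-\sigma)\kappa}+CA .
\end{align*}
Since $\sigma<2$ and $h\le1$, the claim follows.
\end{proof}

\section{Failure of comparison below the threshold}\label{sec:lower}

Let $d\ge2$ and $1<s<\sigma<2$. Put $\gamma\coloneqq\sigma-s\in(0,1)$ and
\[
W(x)\coloneqq|x|^\gamma,\qquad a(x)\coloneqq|x|^s(1+|x|^2)^{-s/2}.
\]
The function $a$ is bounded, its gradient is $(s-1)$-H\"older, and $|x|^s/2\le a(x)\le|x|^s$ for $|x|\le1$. Let $\theta$ be a smooth even probability density supported in $B_\delta(0)$, where $\delta<1/2$, and set $\theta_e(w)\coloneqq\frac12(\theta(w-e)+\theta(w+e))$. Let $\mathcal B$ be the set of pairs $\beta=(r,e)$ with $r\in(0,1/2]$ and $|e|=1$. For a constant $K>0$, define
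\[
G_\beta\phi(x)\coloneqq Ka(x)r^{-\sigma}\int\big(\phi(x+rw)-\phi(x)\big)\theta_e(w)\D w .
\]
As $\theta_e$ is even, $G_\beta$ has the form~\eqref{eq:L} with $\Sigma,b,\rho$ equal to zero and $k(x,z)=Ka(x)|z/r|^{d+\sigma}\theta_e(z/r)$. These kernels are of class $C^s$ in $x$ and satisfy every~(Z$_N$), uniformly in $\beta$.

\begin{lemma}\label{lem:signs}
One can choose $\delta$, $K$ and $K'\ge2$ so that, for all $0<|x|<1$,
\[
\sup_\beta G_\beta W(x)\ge2\qquad\text{and}\qquad-K'\le\inf_\beta G_\beta W(x)\le-2 .
\]
\end{lemma}

\begin{proof}
Write $\hat x=x/|x|$ and $r=t|x|$. Since $\gamma-\sigma=-s$,
\[
G_\beta W(x)=K\frac{a(x)}{|x|^s}\,t^{-\sigma}I(t),\qquad I(t)\coloneqq\int\big(|\hat x+tw|^\gamma-1\big)\theta_e(w)\D w .
\]
By Taylor's formula and evenness, for $t\le1/4$,
\[
I(t)=\tfrac12\gamma t^2\big(1-(2-\gamma)(\hat x\cdot e)^2+O(\delta)+O(t)\big),
\]
uniformly in $\hat x$ and $e$. The expression $1-(2-\gamma)(\hat x\cdot e)^2$ equals $1$ if $e\perp\hat x$ and $\gamma-1<0$ if $e=\hat x$. Fix $\delta$ and $t$ so small that the error terms total at most $(1-\gamma)/2$, and then take $K$ large. This gives the bounds $2$ and $-2$. For arbitrary $t>0$, the expansion and the inequality $I\ge-1$ give $I(t)\ge-C\min\{t^2,1\}\ge-Ct^\sigma$, which provides $K'$.
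\end{proof}

Consider the equation
\begin{equation}\label{eq:counter}
u-\min\Big\{\sup_\beta G_\beta u,\ 1+\inf_\beta G_\beta u\Big\}=0\qquad\text{in }B_1(0).
\end{equation}
It has the form~\eqref{eq:isaacs} with $c=1$ and $\mathcal A=\{*\}\cup\mathcal B$. Indeed, take $(L^{\alpha\beta},\ell^{\alpha\beta})=(G_\beta,0)$ if $\alpha=*$, and $(G_\alpha,1)$ otherwise.

\begin{proposition}\label{prop:counter}
Let $m\coloneqq1/(K'+2)$. Then $u(x)\coloneqq m(1+\min\{|x|,2\}^\gamma)$ is a subsolution and $v(x)\coloneqq\min\{|x|,1\}^\gamma$ is a supersolution of~\eqref{eq:counter}. Moreover, $u\le v$ outside $B_1(0)$ and $u(0)>v(0)$.
\end{proposition}

\begin{proof}
The last sentence holds because $u\le3m\le1$ and $u(0)=m>0=v(0)$.

No $C^2$ function touches $u$ from above at the origin, since $\gamma<1$. Suppose that $\phi$ touches $u$ from above at $x$ with $0<|x|<1$. Then $\phi_\delta\ge u$, with equality at $x$, and all jumps from $x$ land in $B_2(0)$. Hence $G_\beta\phi_\delta(x)\ge mG_\beta W(x)$. By Lemma~\ref{lem:signs}, the minimum in~\eqref{eq:counter} is at least $\min\{2m,1-mK'\}=2m\ge u(x)$.

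Suppose that $\phi$ touches $v$ from below at $x$ with $0<|x|<1$. Then $\phi_\delta\le v\le W$, with equality at $x$. Hence $1+\inf_\beta G_\beta\phi_\delta(x)\le-1\le v(x)$. At the origin $a$ vanishes, so the left-hand side of~\eqref{eq:counter} equals $v(0)=0$ for every test function.
\end{proof}

\section{Proofs of the results in Section~\ref{sec:main}}\label{sec:proofs}

To handle the diffusion we need a form of the Jensen--Ishii lemma~\cite{CIL} that retains a global quadratic bound, as in~\cite{BI,JK}. A proof of the version below is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:JI}
Let $U$ and $-V$ be bounded and upper semicontinuous on $\R^d$ and let $\ve\in(0,1]$. Suppose that $\Psi(x,y)\coloneqq U(x)-V(y)-|x-y|^2/\ve$ has a global maximum at $(\bar x,\bar y)$. For every $\iota\in(0,1)$ there are $x,y,p_1,p_2\in\R^d$ and symmetric matrices $X,Y$ with the following properties, where $p\coloneqq2(x-y)/\ve$.\\
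{\normalfont(a)} $|x-\bar x|+|y-\bar y|+|p_1-p|+|p_2-p|\le\iota$ and $\Psi(x,y)\ge\Psi(\bar x,\bar y)-\iota$.\\
{\normalfont(b)} For all $z\in\R^d$, with error terms taken as $z\to0$,
\begin{align*}
U(x+z)-U(x)-p_1\cdot z&\le\min\big\{4|z|^2/\ve,\ \tfrac12Xz\cdot z+o(|z|^2)\big\},\\
V(y+z)-V(y)-p_2\cdot z&\ge\max\big\{-4|z|^2/\ve,\ \tfrac12Yz\cdot z+o(|z|^2)\big\}.
\end{align*}
{\normalfont(c)} $Xz\cdot z-Yz'\cdot z'\le6|z-z'|^2/\ve+\iota(|z|^2+|z'|^2)$ for all $z,z'\in\R^d$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\underline{Part (a).} Let $u$ be a subsolution and $v$ a supersolution with $u\le v$ outside $\Omega$. Suppose that $S\coloneqq u(x_0)-v(x_0)>0$ for some $x_0$.

\smallskip\noindent\emph{Step 1: localisation.}
Take a smooth $\psi\ge0$ with $\psi(0)=0$ that equals $\|u\|_\infty+\|v\|_\infty+1$ outside the unit ball, and let $\psi_T(x)\coloneqq\psi((x-x_0)/T)$. By~(A) and the bound $k\le\Lambda$, we have $\sup_{\alpha,\beta}\|L^{\alpha\beta}\psi_T\|_\infty\to0$ as $T\to\infty$. Fix $T$ for which this supremum is at most $c_0S/2$, and replace $u$ by $u-\psi_T$. Since $c\psi_T\ge0$, the new function satisfies $F(\cdot,u)\le c_0S/2$ in the viscosity sense. We still have $u\le v$ outside $\Omega$ and $u(x_0)-v(x_0)=S$. In addition, $u(x)\le\inf v-1$ when $|x-x_0|\ge T$.

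Let $R\ge1$ bound $|u|$ and $|v|$. From now on, $C$ may depend on $R$ and on the data, but not on the controls or on the parameters $\eta,\ve,n,\iota$ introduced below.

\smallskip\noindent\emph{Step 2: change of unknown and doubling.}
Fix $\eta\in(0,1/(16R)]$ with $8\eta R^2<\min\{1,S\}$, and set
\[
U\coloneqq u+4\eta u^2,\qquad V\coloneqq v-4\eta v^2 .
\]
The maps $t\mapsto t\pm4\eta t^2$ have derivatives in $[1/2,3/2]$ on $[-R,R]$. Hence $U$ and $-V$ are upper semicontinuous. Moreover,
\begin{equation}\label{eq:UV}
0\le U(x)-V(y)-\big(u(x)-v(y)\big)\le8\eta R^2\qquad\text{for all }x,y.
\end{equation}
For $\ve\le1$, the function $\Psi_\ve(x,y)\coloneqq U(x)-V(y)-|x-y|^2/\ve$ is negative outside a fixed compact set, and $\Psi_\ve(x_0,x_0)\ge S$. It therefore attains its maximum $m_\ve\ge S$ at some $(x_\ve,y_\ve)$. Put $h_\ve\coloneqq|x_\ve-y_\ve|$. Since $m_\ve$ is bounded and monotone in $\ve$, and $m_{2\ve}-m_\ve\ge h_\ve^2/(2\ve)$, we have
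\begin{equation}\label{eq:A0}
h_\ve^2/\ve\to0\qquad\text{as }\ve\to0 .
\end{equation}
Any limit point of $(x_\ve,y_\ve)$ has the form $(x_*,x_*)$ with $U(x_*)-V(x_*)\ge S$. By~\eqref{eq:UV}, $u(x_*)>v(x_*)$, so $x_*\in\Omega$. Fix $\ve$ so small that $x_\ve,y_\ve\in\Omega$ and $h_\ve<h_0$.

Fix an integer $n\ge0$ and apply Lemma~\ref{lem:JI} at $(x_\ve,y_\ve)$. Define $h,p,A$ from $\xi\coloneqq x-y$ as in Section~\ref{sec:couplings}. We take $\iota$ so small that $x,y\in\Omega$, $h\le h_0$ and $\iota+8\eta R^2<S$. Set
\[
f_0(z)\coloneqq U(x+z)-U(x),\qquad g_0(z)\coloneqq V(y+z)-V(y).
\]
The inequality $\Psi_\ve(x+z,y+z')\le\Psi_\ve(x,y)+\iota$ reads
\begin{equation}\label{eq:f0g0}
f_0(z)-g_0(z')\le p\cdot(z-z')+|z-z'|^2/\ve+\iota .
\end{equation}
Since $f_0(0)=g_0(0)=0$, the pair $(f,g)\coloneqq(f_0-\iota,g_0+\iota)$ is admissible.

Let $P\coloneqq1+8\eta u(x)$ and $Q\coloneqq1-8\eta v(y)$, both of which lie in $[1/2,3/2]$. If $t=u(x+z)-u(x)$, then $f_0(z)=Pt+4\eta t^2$ and $|f_0(z)|\le2|t|$. The same computation applies to $v$, and we obtain
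\begin{equation}\label{eq:gain}
P\big(u(x+z)-u(x)\big)\le f_0(z)-\eta f_0(z)^2,\qquad
Q\big(v(y+z)-v(y)\big)\ge g_0(z)+\eta g_0(z)^2 .
\end{equation}

\smallskip\noindent\emph{Step 3: the viscosity inequalities.}
Define
\begin{align*}
\phi(x+z)&\coloneqq u(x)+P^{-1}\big(p_1\cdot z+\tfrac12(X+\iota I)z\cdot z\big),\\
\tilde\phi(y+z)&\coloneqq v(y)+Q^{-1}\big(p_2\cdot z+\tfrac12(Y-\iota I)z\cdot z\big).
\end{align*}
By~\eqref{eq:gain} and Lemma~\ref{lem:JI}(b), $\phi\ge u$ on $B_\delta(x)$ and $\tilde\phi\le v$ on $B_\delta(y)$ for all small $\delta$. Choose such a $\delta\le2^{-n-1}$ for which the jumps with $|z|<\delta$ contribute at most $\iota$ in absolute value to $L^{\alpha\beta}\phi_\delta(x)$ and to $L^{\alpha\beta}\tilde\phi_\delta(y)$, for all $\alpha,\beta$. This is possible because $\phi,\tilde\phi$ are polynomials, $k\le\Lambda$ and $\rho$ has mass at most $\Lambda$.

The supersolution inequality provides $\alpha$ such that the first inequality below holds for every $\beta$. For this $\alpha$, the subsolution inequality provides $\beta$ such that the second holds. Dropping the superscripts,
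\[
c(y)v(y)-L\tilde\phi_\delta(y)-\ell(y)\ge-\iota,\qquad
c(x)u(x)-L\phi_\delta(x)-\ell(x)\le c_0S/2+\iota .
\]
Multiply these by $Q$ and $P$ respectively and subtract. We have $|P-1|+|Q-1|\le C\eta$ and, by~\eqref{eq:UV}, $u(x)-v(y)\ge S-\iota-8\eta R^2>0$. Therefore
\begin{equation}\label{eq:main}
c_0S/2\le PL\phi_\delta(x)-QL\tilde\phi_\delta(y)+C\big(\eta+\omega(h)+\iota\big).
\end{equation}

\smallskip\noindent\emph{Step 4: the difference of the operators.}
We bound the parts of $PL\phi_\delta(x)-QL\tilde\phi_\delta(y)$ in turn.

By Lemma~\ref{lem:JI}(c), applied to corresponding columns of $\Sigma(x)$ and $\Sigma(y)$, the diffusion terms contribute at most $C(A+\iota)$. The drift terms contribute $b(x)\cdot p_1-b(y)\cdot p_2\le C(A+\iota)$. The jumps with $|z|<\delta$ contribute at most $3\iota$.

For $|z|\ge\delta$ we use~\eqref{eq:gain}. Since $f_0-g_0\le\iota$ by~\eqref{eq:f0g0}, the finite measures contribute at most
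\[
\int_{|z|\ge\delta}(f_0-g_0)\,\D\rho_x+\int_{|z|\ge\delta}g_0\,\D(\rho_x-\rho_y)\le C\big(\iota+\omega(h)\big).
\]
The measures $\nu_{x,j},\nu_{y,j}$ with $j>n$ are carried by $\{|z|<2^{-n}\}$. By the global bounds in Lemma~\ref{lem:JI}(b), their restrictions to $\{|z|\ge\delta\}$ contribute at most $C\ve^{-1}2^{-n(2-\sigma)}$ in total. The measures with $j\le n$ are carried by $\{|z|\ge\delta\}$ and contribute at most
\[
\sum_{j=0}^n\Big[\int(f_0-\eta f_0^2-p_1\cdot z)\,\D\nu_{x,j}-\int(g_0+\eta g_0^2-p_2\cdot z)\,\D\nu_{y,j}\Big]
\le\sum_{j=0}^n\cJ(\nu_{x,j},\nu_{y,j})+C2^{n\sigma}\iota .
\]
Here we replaced $f_0,g_0,p_1,p_2$ by $f,g,p,p$. This changes each integrand by at most $C\iota$, and the total mass is at most $C2^{n\sigma}$.

Inserting these bounds and Theorem~\ref{thm:cost} into~\eqref{eq:main} gives
\[
c_0S/2\le C\big(\eta+\omega(h)+A+h^\kappa/\eta+\ve^{-1}2^{-n(2-\sigma)}+2^{n\sigma}\iota\big).
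\]
Let $\iota\to0$, so that $h\to h_\ve$, and then let $n\to\infty$. We obtain
\[
c_0S/2\le C\big(\eta+\omega(h_\ve)+h_\ve^2/\ve+h_\ve^\kappa/\eta\big).
\]
By~\eqref{eq:A0}, letting $\ve\to0$ leaves $c_0S/2\le C\eta$. This is false for small $\eta$, which proves part~(a).

\underline{Part (b).} This is Proposition~\ref{prop:counter}, together with Remark~\ref{rem:Cs}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:symbols}]
We use the kernel estimate~\cite[Ch.~VI, \S4, Prop.~1]{Stein}. For a symbol in $S^\sigma_{1,0}$, the inverse Fourier transform in $\zeta$ is, away from $z=0$, a smooth function $K(x,z)$ with
\[
|\partial_x^m\partial_z^nK(x,z)|\le C'_{m,n}|z|^{-d-\sigma-|n|},
\]
where the constants depend only on $d$, $\sigma$ and the bounds on the symbol. By the formula for $q$, the density of $\nu_x$ is $-K(x,-z)$. Let $k(x,z)$ be this density multiplied by $|z|^{d+\sigma}$, and let $\rho_x$ be the restriction of $\nu_x$ to $\{|z|\ge1\}$. The estimate gives~(Z$_N$) for every $N$ and the conditions on $\rho$ in~(A). It also bounds $D_x^2k$, so~(X$_2$) holds by Lemma~\ref{lem:root}.

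It remains to check the drift. Take $Z\in C_c^\infty(\R^d;\R^d)$ with $Z(z)=z$ for $|z|\le1$. Applying $L$ to $Z(\cdot-x)$ at the point $x$ gives
\[
b(x)+\int Z\,\D\rho_x=-(2\pi)^{-d}\int q(x,\zeta)\widehat Z(\zeta)\,\D\zeta,
\qquad\widehat Z(\zeta)\coloneqq\int e^{-iz\cdot\zeta}Z(z)\,\D z .
\]
Both integrals in the first identity are bounded and Lipschitz in $x$, uniformly in the controls, and hence so is $b$. Theorem~\ref{thm:main}(a) applies with $s=2$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

For kernels that are smooth in the jump variable, degenerate Isaacs equations with jumps behave like their second-order counterparts: two bounded derivatives in the state variable always give comparison. The smoothness actually required equals the order of the operators. Neither symmetry of the kernels nor a Lipschitz transport between them is needed.

Some questions are not settled here. We do not decide the endpoint $s=\sigma$. The counterexample uses jumps orthogonal to the position, so we do not claim that the threshold is sharp when $d=1$. The number of derivatives in~(Z$_N$) has not been optimised. That assumption is used only through Lemma~\ref{lem:ball} and the bound $k\le\Lambda$, but our results say nothing about singular L\'evy measures or about densities that are merely measurable in $z$.

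\begin{thebibliography}{99}

\bibitem{AT}
O.~Alvarez and A.~Tourin.
Viscosity solutions of nonlinear integro-differential equations.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 13:293--317, 1996.

\bibitem{ATW}
M.~Arnaudon, A.~Thalmaier, and F.-Y. Wang.
Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below.
\emph{Bull. Sci. Math.}, 130:223--233, 2006.

\bibitem{BI}
G.~Barles and C.~Imbert.
Second-order elliptic integro-differential equations: viscosity solutions' theory revisited.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 25:567--585, 2008.

\bibitem{BM}
G.~Barles and F.~Murat.
Uniqueness and the maximum principle for quasilinear elliptic equations with quadratic growth conditions.
\emph{Arch. Rational Mech. Anal.}, 133:77--101, 1995.

\bibitem{CS}
L.~Caffarelli and L.~Silvestre.
Regularity theory for fully nonlinear integro-differential equations.
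\emph{Comm. Pure Appl. Math.}, 62:597--638, 2009.

\bibitem{CLLT}
A.~Ciomaga, T.~M. L\^e, O.~Ley, and E.~Topp.
Comparison principle for general nonlocal Hamilton--Jacobi equations with superlinear gradient, 2024.
arXiv:2409.11124.

\bibitem{CIL}
M.~G. Crandall, H.~Ishii, and P.-L. Lions.
User's guide to viscosity solutions of second order partial differential equations.
\emph{Bull. Amer. Math. Soc.}, 27:1--67, 1992.

\bibitem{DFKN}
S.~Della~Corte, F.~Fuchs, R.~C. Kraaij, and M.~Nendel.
A comparison principle based on couplings of partial integro-differential operators, 2024.
arXiv:2410.19566.

\bibitem{Girsanov}
I.~V. Girsanov.
An example of non-uniqueness of the solution of the stochastic equation of K.~Ito.
\emph{Theory Probab. Appl.}, 7:325--331, 1962.

\bibitem{Glaeser}
G.~Glaeser.
Racine carr\'ee d'une fonction diff\'erentiable.
\emph{Ann. Inst. Fourier}, 13:203--210, 1963.

\bibitem{GKM}
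J.~Gonz\'alez~C\'azares, D.~Kramer-Bang, and A.~Mijatovi\'c.
Asymptotically optimal Wasserstein couplings for the small-time stable domain of attraction, 2024.
arXiv:2411.03609.

\bibitem{GMS}
N.~Guillen, C.~Mou, and A.~\'Swi\k{e}ch.
Coupling L\'evy measures and comparison principles for viscosity solutions.
\emph{Trans. Amer. Math. Soc.}, 372:7327--7370, 2019.

\bibitem{Ishii}
H.~Ishii.
On uniqueness and existence of viscosity solutions of fully nonlinear second-order elliptic PDEs.
\emph{Comm. Pure Appl. Math.}, 42:15--45, 1989.

\bibitem{JK}
E.~R. Jakobsen and K.~H. Karlsen.
A ``maximum principle for semicontinuous functions'' applicable to integro-partial differential equations.
\emph{NoDEA Nonlinear Differential Equations Appl.}, 13:137--165, 2006.

\bibitem{Kolmogorov}
A.~N. Kolmogorov.
On inequalities between the upper bounds of the successive derivatives of an arbitrary function on an infinite interval.
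\emph{Amer. Math. Soc. Translation}, no.~4, 1949.

\bibitem{LMS}
M.~Liero, A.~Mielke, and G.~Savar\'e.
Optimal entropy-transport problems and a new Hellinger--Kantorovich distance between positive measures.
\emph{Invent. Math.}, 211:969--1117, 2018.

\bibitem{LW}
D.~Luo and J.~Wang.
Refined basic couplings and Wasserstein-type distances for SDEs with L\'evy noises.
\emph{Stochastic Process. Appl.}, 129:3129--3173, 2019.

\bibitem{MS}
C.~Mou and A.~\'Swi\k{e}ch.
Uniqueness of viscosity solutions for a class of integro-differential equations.
\emph{NoDEA Nonlinear Differential Equations Appl.}, 22:1851--1882, 2015.

\bibitem{PS}
R.~S. Phillips and L.~Sarason.
Elliptic-parabolic equations of the second order.
\emph{J. Math. Mech.}, 17:891--917, 1968.

\bibitem{Sayah}
A.~Sayah.
\'Equations d'Hamilton--Jacobi du premier ordre avec termes int\'egro-diff\'erentiels, I and II.
\emph{Comm. Partial Differential Equations}, 16:1057--1093, 1991.

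\bibitem{Soner}
H.~M. Soner.
Optimal control of jump-Markov processes and viscosity solutions.
In \emph{Stochastic differential systems, stochastic control theory and applications}, pages 501--511. Springer, 1988.

\bibitem{Stein}
E.~M. Stein.
\emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}.
Princeton University Press, 1993.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:JI}}\label{app}

We follow the argument in the appendix of~\cite{CIL}, keeping track of global maxima. Define
\[
U^\ve(x)\coloneqq\max_{x'}\{U(x')-3|x'-x|^2/\ve\},\qquad
V_\ve(y)\coloneqq\min_{y'}\{V(y')+3|y'-y|^2/\ve\},
\]
and $\Phi(x,y)\coloneqq U^\ve(x)-V_\ve(y)-3|x-y|^2/\ve$. The functions $U^\ve$, $-V_\ve$ and $\Phi$ are semiconvex, and hence continuous. For $a_1,a_2,a_3\in\R^d$,
\begin{equation}\label{eq:three}
3\sum_i|a_i|^2=\Big|\sum_ia_i\Big|^2+\sum_{i<j}|a_i-a_j|^2 .
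\end{equation}
Thus $\Phi\le\max\Psi$, with equality at $\hat w\coloneqq\big((2\bar x+\bar y)/3,(\bar x+2\bar y)/3\big)$.

For $\tau\in(0,1)$ let $\Phi_\tau(w)\coloneqq\Phi(w)-\tau|w-\hat w|^2$, and choose $H$ such that $\Phi_\tau+H|\cdot|^2$ is convex. For each $q\in\R^{2d}$ with $|q|\le\tau^2$, the function $w\mapsto\Phi_\tau(w)-q\cdot w$ has a global maximum, and every maximiser lies within distance $\tau$ of $\hat w$. Let $\Gamma$ be the compact set of all these maximisers. By semiconvexity, $\Phi_\tau$ is differentiable at each of them, with gradient $q$. If $w,w'\in\Gamma$ have gradients $q,q'$, then for every $w''$,
\[
\Phi_\tau(w)+q\cdot(w''-w)-H|w''-w|^2\le\Phi_\tau(w'')\le\Phi_\tau(w)+q\cdot(w'-w)+q'\cdot(w''-w').
\]
Hence $(q-q')\cdot(w''-w')\le H|w''-w|^2$. Taking $w''-w'$ of length $|w-w'|$ in the direction of $q-q'$ gives $|q-q'|\le4H|w-w'|$. A Lipschitz map therefore sends $\Gamma$ onto a ball, so $\Gamma$ has positive Lebesgue measure.

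By Alexandrov's theorem~\cite[Thm~A.2]{CIL}, a semiconvex function has a second-order Taylor expansion at almost every point. We may thus pick $(x^\circ,y^\circ)\in\Gamma$ such that $U^\ve$ has one at $x^\circ$, with gradient $p_1$ and Hessian $X$, and $V_\ve$ has one at $y^\circ$, with gradient $p_2$ and Hessian $Y$. Maximality gives $p_i=6(x^\circ-y^\circ)/\ve+O(\tau)$ for $i=1,2$ and, for all $z,z'$,
\begin{multline*}
\big(U^\ve(x^\circ+z)-U^\ve(x^\circ)-p_1\cdot z\big)-\big(V_\ve(y^\circ+z')-V_\ve(y^\circ)-p_2\cdot z'\big)\\
\le3|z-z'|^2/\ve+\tau(|z|^2+|z'|^2).
\end{multline*}
This implies~(c) when $2\tau\le\iota$. Setting $z'=0$ or $z=0$ gives the global bounds in~(b) for $U^\ve$ and $V_\ve$.

Let $x$ and $y$ attain the extrema that define $U^\ve(x^\circ)$ and $V_\ve(y^\circ)$. Then, for all $z$,
\[
U(x+z)-U(x)\le U^\ve(x^\circ+z)-U^\ve(x^\circ),\qquad
V(y+z)-V(y)\ge V_\ve(y^\circ+z)-V_\ve(y^\circ),
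\]
which proves~(b). Finally, apply~\eqref{eq:three} with $a_1=x-x^\circ$, $a_2=x^\circ-y^\circ$ and $a_3=y^\circ-y$ to get
\[
\Phi(x^\circ,y^\circ)=\Psi(x,y)-\ve^{-1}\sum_{i<j}|a_i-a_j|^2 .
\]
As $\tau\to0$, we have $(x^\circ,y^\circ)\to\hat w$, so the left-hand side tends to $\max\Psi$. Consequently $\Psi(x,y)\to\max\Psi$ and each $a_i$ tends to $(\bar x-\bar y)/3$. It follows that $(x,y)\to(\bar x,\bar y)$ and $p_i-2(x-y)/\ve\to0$. Hence~(a) holds for small $\tau$.\qed

\end{document}
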